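\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\makeatletter
\@addtoreset{equation}{section}
\def\subsection{\@startsection{subsection}{2}{\z@}{-3.25ex plus -1ex minus -.2ex}{-.1em}{\large\bfseries}}
\makeatother
\renewcommand{\theequation}{\thesection.\arabic{equation}}
\newtheorem{fact}{Fact}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\newcommand{\proof}{\noindent{\bf Proof\ \ }}
\newcommand{\qed}{\hfill$\Box$\bigskip}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\U}{{\cal U}}
\newcommand{\supp}{{\rm supp\,}}

\title{Asymptotic $c_0$ spaces and uniqueness of coarse structure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct a reflexive, non-superreflexive Banach space which contains no $l_p$ and is determined, up to isomorphism, by its coarse structure, hence also by its uniform structure. The proof rests on a linearization theorem for strongly asymptotic $c_0$ spaces. The same theorem shows that the coarse retracts of Tsirelson's original space are exactly its complemented subspaces.
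\end{abstract}

\section{Introduction}

Much of the recent progress in the non-linear classification of Banach spaces has come in the form of examples. Among them are:
\begin{description}
\item[(i)] two separable spaces which are Lipschitz equivalent but not isomorphic [O.26],
\item[(ii)] a space whose uniform homeomorphism class splits into exactly three isomorphism classes [S.26],
\item[(iii)] an infinite-dimensional space into which Hilbert space does not coarsely embed [B-L-S.18].
\end{description}
In the first two examples the metric forgets a part of the linear structure. In the third, which is Tsirelson's original space, the metric turns out to remember a great deal even at large distances. We shall show that for some relatives of this space it remembers everything.

\subsection{}\label{question}
A map $f:X\to Y$ between Banach spaces is {\em coarse} if
$$
L=\sup\{\|f(x)-f(x')\| : \|x-x'\|\le 1\}<\infty .
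$$
Subdividing a segment, we then get
\begin{equation}\label{large}
\|f(x)-f(x')\|\le L(\|x-x'\|+1)\qquad\mbox{for } x,x'\in X .
\end{equation}
We say that $Y$ is a {\em coarse retract} of $X$ if there are coarse maps $f:Y\to X$ and $g:X\to Y$ such that $g\circ f$ is at bounded distance from the identity. If the same is true of $f\circ g$, the spaces are {\em coarsely equivalent}. Uniformly homeomorphic spaces are coarsely equivalent.

A space $X$ is {\em determined by its coarse (uniform) structure} if every Banach space coarsely equivalent (uniformly homeomorphic) to $X$ is isomorphic to $X$. Ribe [R.84] showed that a separable space need not be determined by its uniform structure.

\subsection{}\label{known}
The positive results are few. The spaces known to be determined by their uniform structure include $l_2$ (Enflo [E.70]), $l_p$ for $1<p<\infty$ (Johnson, Lindenstrauss and Schechtman [J-L-S.96]), finite sums of $l_p$ spaces with exponents in $(1,\infty)\setminus\{2\}$ ([J-L-S.96] and Kalton and Randrianarivony [K-R.08]), and certain $l_p$-sums of finite-dimensional spaces (Kalton [K.13]).

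As far as we know, all the infinite-dimensional examples in the literature are superreflexive and contain some $l_p$. Both features are used in the proofs. Superreflexivity makes it possible to differentiate Lipschitz maps between ultrapowers, and the structure theory of $l_p$ identifies the space which results. So one is led to the following question.

\medskip
{\em Is there an infinite-dimensional space, determined by its uniform structure, which is not superreflexive? Is there one which contains no copy of $c_0$ or of any $l_p$?}

\subsection{}\label{tsirelson}
The first candidates without $l_p$ are the Figiel--Johnson version $T$ of Tsirelson's space and its convexifications $T^p$. They all fail. It is proved in [J-L-S.96] that for $1\le p<\infty$ the space $T^p$ is uniformly homeomorphic to $T^p\oplus l_p$; see also [Br.17] for the coarse setting. The remote finite-dimensional parts of $T^p$ look like $l_p^n$, and a uniform homeomorphism can assemble them into a copy of $l_p$.

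For $p=\infty$ this cannot happen. We use the notion of an asymptotic $c_0$ space, introduced in [M-T.93] and freed from the basis in [M-M-T.95]. Tsirelson's original space $T^*$ [Ts.74] is the model example. Baudier, Lancien, Motakis and Schlumprecht proved the following ([B-L-M-S.21], Theorem A), extending [B-L-S.18].

\begin{fact}\label{blms}
A Banach space which coarsely embeds into a reflexive asymptotic $c_0$ space is reflexive and asymptotic $c_0$.
\end{fact}

Such spaces are far from superreflexive, so the linearization used for $l_p$ does not apply to them.

\subsection{}\label{results}
We shall work in a smaller class, in which successive vectors are replaced by disjoint ones. The condition appears in [J-L-S.96] for finite $p$, and the name comes from [D-F-K-O.07].

\medskip
\noindent{\bf Definition\ \ } A space with a $1$-unconditional basis is {\em strongly asymptotic $c_0$} if there is a constant $C$ with the following property. For every $n$ there is $N$ such that
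$$
\|x_1+\dots+x_n\|\le C\max_j\|x_j\|
$$
whenever $x_1,\dots,x_n$ are disjointly supported in $(N,\infty)$.

\medskip
Such a space is asymptotic $c_0$, and $T^*$ is an example (see [C-S.89], [D-F-K-O.07]). In this class coarse retractions can be linearized up to a compact error.

\begin{thm}\label{retract}
Let $X$ be a reflexive strongly asymptotic $c_0$ space and let $Y$ be a coarse retract of $X$. Then there are operators $A:Y\to X$ and $B:X\to Y$ such that $BA-I_Y$ is compact.

If, in addition, $X$ is a coarse retract of $Y$, then there are also operators $A':X\to Y$ and $B':Y\to X$ such that $B'A'-I_X$ is compact.
\end{thm}

Our main result answers both parts of the question in~\ref{known}.

\begin{thm}\label{main}
There is a reflexive Banach space $X$ with an unconditional basis such that
\begin{description}
\item[(a)] $X$ contains $l_\infty^n$'s uniformly, and so is not superreflexive;
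\item[(b)] $X$ contains no copy of $c_0$ or of $l_p$, $1\le p<\infty$;
\item[(c)] every Banach space coarsely equivalent to $X$ is isomorphic to $X$.
\end{description}
There are continuum many such spaces which are pairwise totally incomparable.
\end{thm}

In (c) it is enough that each of the two spaces be a coarse retract of the other. The space $T^*$ itself is discussed in~\ref{Tstar}. We describe all its coarse retracts, but we do not decide whether it is determined by its coarse structure.

The proof of Theorem~\ref{retract} starts from the ultrapower method of Heinrich and Mankiewicz [H-M.82], as it is used in [J-L-S.96]. Only one summand of the ultrapower allows differentiation. On the other we extend Lipschitz maps instead, and then average as Lindenstrauss did in [L.64]. Johnson, Maurey and Schechtman [J-M-S.09] have earlier turned Lipschitz factorizations into linear ones, both under a differentiability assumption and through $L_1$.

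The space in Theorem~\ref{main} is isomorphic to its hyperplanes but to none of its subspaces of infinite codimension. A space with this behaviour was built by Gowers and Maurey [G-M.97]. We need a strongly asymptotic $c_0$ one, and we obtain it by a simple transformation of a known space.

\section{Preliminaries}

\subsection{}\label{notation}
All spaces are real. For bases, block sequences, small perturbations and Fredholm theory we follow [L-T.77]. A space with a $1$-unconditional basis is regarded as a lattice of sequences, and $P_N$ is the projection onto the first $N$ coordinates. For $J\subset\N$ we write $Jx$ for the restriction of $x$ to $J$.

The vector $|x_1|\vee\dots\vee|x_n|$ is a disjoint sum of restrictions of the $|x_j|$. Hence the inequality in the definition in~\ref{results} is equivalent to
\begin{equation}\label{lattice}
\bigl\|\,|x_1|\vee\dots\vee|x_n|\,\bigr\|\le C\max_j\|x_j\|
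\qquad\mbox{whenever } P_Nx_1=\dots=P_Nx_n=0 ,
\end{equation}
with no disjointness assumed.

An operator is {\em upper semi-Fredholm} if its range is closed and its kernel is finite-dimensional. This is so for $A$ whenever $BA-I$ is compact for some operator $B$.

\subsection{}\label{ultra}
Fix a free ultrafilter $\U$ on $\N$. Let $W$ be reflexive and let $W_\U$ be its ultrapower. The weak limit along $\U$ is a norm one projection $\pi_W$ of $W_\U$ onto the diagonal copy of $W$. Thus
$$
W_\U=W\oplus W_0 ,
$$
where $W_0$ consists of the classes of bounded sequences which are weakly null along $\U$. An operator $A:V\to W$ between reflexive spaces induces an operator $A_0:V_0\to W_0$, and $A_0=0$ if $A$ is compact.

The next lemma goes back to [H-M.82].

\begin{lemma}\label{blowdown}
Let $V$ and $W$ be reflexive and let $V$ be a coarse retract of $W$. Then there are Lipschitz maps $h:V\to W\oplus W_0$ and $r:W\oplus W_0\to V$ with $r\circ h=I_V$.
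\end{lemma}
\proof Let $f:V\to W$ and $g:W\to V$ be as in~\ref{question}. By (\ref{large}), the formulas
$$
h(v)=\bigl(n^{-1}f(nv)\bigr)_n,\qquad
r\bigl((w_n)_n\bigr)=\pi_V\bigl(n^{-1}g(nw_n)\bigr)_n
$$
define Lipschitz maps. Since $n^{-1}g(f(nv))\to v$, we have $r(h(v))=v$.\qed

\subsection{}\label{average}
We need two ways of producing linear operators. The first is the theorem of Aronszajn, Christensen and Mankiewicz: a Lipschitz map from a separable Banach space into a reflexive one is G\^ateaux differentiable at some point (see [B-L.00], Chapter 6). The second is due to Lindenstrauss [L.64]. We recall its proof by invariant means (see [B-L.00], Chapter 7).

\begin{lemma}\label{mean}
Let $E_1$ be a subspace of a Banach space $E$ and let $V$ be reflexive. If a Lipschitz map $R:E\to V$ is linear on $E_1$, then some bounded operator from $E$ to $V$ agrees with $R$ on $E_1$.
\end{lemma}
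\proof Denote by integrals invariant means on the abelian groups $E_1$ and $E$, applied weakly to bounded $V$-valued functions. The map
$$
R_1(z)=\int_{E_1}\bigl(R(z+e)-R(e)\bigr)\,de
$$
is Lipschitz. By invariance and linearity on $E_1$, it satisfies $R_1(z+e)=R_1(z)+R(e)$ for $z\in E$ and $e\in E_1$. Put
$$
R_2(z)=\int_E\bigl(R_1(z'+z)-R_1(z')\bigr)\,dz' .
$$
This map is additive and $\|R_2(z)\|\le{\rm Lip}(R)\|z\|$, so it is a bounded operator. It equals $R$ on $E_1$.\qed

\subsection{}\label{G}
A basis is {\em tight by support} if no two disjointly supported block subspaces are isomorphic. The first such basis was found by Gowers [G.94]. We shall use the following result of Ferenczi and Rosendal [F-R.12].

\begin{fact}\label{FR}
There is a strongly asymptotic $c_0$ space $G$ whose normalized $1$-unconditional basis $\{g_k\}$ is tight by support.
\end{fact}

This is the space $X_u^*$ of [F-R.12], the dual of a space constructed by Argyros, Deliyanni, Kutzarova and Manoussakis [A-D-K-M.98]. Nothing else about its construction will be needed.

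No block sequence of $\{g_k\}$ is equivalent to the unit vector basis of $c_0$ or $l_p$, since its even and odd terms would then span isomorphic subspaces. So $G$ contains none of these spaces. Every subsequence of $\{g_k\}$ also has the properties in Fact~\ref{FR}.

\section{Coarse retracts}

\subsection{}\label{fep}
We say that a Banach space $M$ has the {\em finite extension property} if there is a constant $C$ such that, for every metric space $(Z,d)$ and every finite $F\subset Z$, each $L$-Lipschitz map $F\to M$ has a $CL$-Lipschitz extension $Z\to M$. The property is isomorphically invariant and passes to complemented subspaces.

\begin{lemma}\label{mcshane}
If $X$ is a reflexive strongly asymptotic $c_0$ space, then $X_0$ has the finite extension property.
\end{lemma}
\proof A bounded sequence in $X$ is weakly null along $\U$ exactly when each of its coordinates tends to $0$ along $\U$. Hence $X_0$ is a sublattice of the Banach lattice $X_\U$. Moreover, for any fixed $N$, an element of $X_0$ is unchanged if $I-P_N$ is applied to every term of a sequence representing it. So (\ref{lattice}) gives
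\begin{equation}\label{AM}
\bigl\|\,|z_1|\vee\dots\vee|z_n|\,\bigr\|\le C\max_j\|z_j\|
\end{equation}
for all $n$ and all $z_1,\dots,z_n\in X_0$.

Let $m:F\to X_0$ be $L$-Lipschitz; we may assume that $F$ has at least two points. We use McShane's formula, with a suitable vector in the role of the constant function. Set
$$
u=\bigvee_{a\ne b\in F}\frac{|m(a)-m(b)|}{d(a,b)},\qquad
\tilde m(z)=\bigwedge_{a\in F}\bigl(m(a)+d(z,a)\,u\bigr).
$$
By (\ref{AM}), $\|u\|\le CL$. For $a,b\in F$ we have $m(b)\le m(a)+d(a,b)u$, so $\tilde m$ extends $m$. Finally,
$$
|\tilde m(z)-\tilde m(z')|\le d(z,z')\,u\qquad\mbox{for } z,z'\in Z,
$$
so $\tilde m$ is $CL$-Lipschitz.\qed

\subsection{}\label{linearization}
The next proposition says that a summand with the finite extension property contributes only a compact operator to a factorization of the identity of a reflexive space.

\begin{prop}\label{linear}
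Let $V$ and $W$ be reflexive, with $V$ separable, and let $M$ have the finite extension property. Suppose that $h:V\to W\oplus M$ and $r:W\oplus M\to V$ are Lipschitz and $r\circ h=I_V$. Then there are operators $A:V\to W$ and $B:W\to V$ such that $BA-I_V$ is compact.
\end{prop}
\proof Direct sums will carry the maximum norm. Write $h=(h_1,h_2)$, and let $L$ bound the Lipschitz constants of $h$ and $r$. Choose a point $v_0$ at which $h_1$ has a G\^ateaux derivative $A:V\to W$. Thus
$$
A_t(v):=t^{-1}\bigl(h_1(v_0+tv)-h_1(v_0)\bigr)\longrightarrow Av
$$
in norm as $t\to0$, for every $v\in V$. Fix also a linear isometric embedding $J:V\to l_\infty$.

Consider pairs $\alpha=(F,t)$, where $t>0$ and $F$ is a finite subset of $V$ containing $0$. The finite extension property gives a $CLt$-Lipschitz map $m_\alpha:l_\infty\to M$ with
$$
m_\alpha(Jv)=h_2(v_0+tv)\qquad\mbox{for } v\in F .
$$
Define $R_\alpha:W\oplus l_\infty\to V$ by
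$$
R_\alpha(w,\xi)=t^{-1}\Bigl(r\bigl(h_1(v_0)+tw,\ m_\alpha(\xi)\bigr)-v_0\Bigr).
$$
The Lipschitz constant of $R_\alpha$ is at most $L'=L\max(1,CL)$, and $R_\alpha(0,0)=0$. For $v\in F$ the identity $r\circ h=I_V$ gives $R_\alpha(A_t(v),Jv)=v$. Therefore
\begin{equation}\label{almost}
\|R_\alpha(Av,Jv)-v\|\le L'\,\|Av-A_t(v)\|\qquad\mbox{for } v\in F .
\end{equation}

Direct the pairs $\alpha$ by increasing $F$ and decreasing $t$, and take an ultrafilter containing all the tails of this directed set. Since $V$ is reflexive, the maps $R_\alpha$ converge along it, pointwise in the weak topology, to an $L'$-Lipschitz map $R:W\oplus l_\infty\to V$. By (\ref{almost}),
$$
R(Av,Jv)=v\qquad\mbox{for all } v\in V .
$$
In particular $R$ is linear on the subspace $\{(Av,Jv):v\in V\}$. Lemma~\ref{mean} now provides operators $B:W\to V$ and $D:l_\infty\to V$ such that
$$
I_V=BA+DJ .
$$

It remains to see that $DJ$ is compact. As $V$ is reflexive, $J$ maps its unit ball onto a weakly compact set, and $D$ is a weakly compact operator. By the Dunford--Pettis property of $l_\infty$, such an operator maps weakly compact sets onto norm compact sets.\qed

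\subsection{}\label{proofretract}
{\bf Proof of Theorem~\ref{retract}}\ \
Let $f:Y\to X$ and $g:X\to Y$ be as in~\ref{question}, and let $K=\sup_y\|g(f(y))-y\|$. By (\ref{large}), applied to $g$,
$$
\|y-y'\|\le 2K+L\bigl(\|f(y)-f(y')\|+1\bigr).
$$
So $f$ is a coarse embedding, and $Y$ is reflexive by Fact~\ref{blms}. If $Q$ is a countable dense subset of $X$, every point of $Y$ is within $K+L$ of $g(Q)$. Hence $\bigcup_n n^{-1}g(Q)$ is dense, and $Y$ is separable.

By Lemmas~\ref{blowdown} and~\ref{mcshane} we can apply Proposition~\ref{linear} with $V=Y$, $W=X$ and $M=X_0$. This gives $A$ and $B$.

Since $BA-I_Y$ is compact, the induced operators $A_0:Y_0\to X_0$ and $B_0:X_0\to Y_0$ satisfy $B_0A_0=I_{Y_0}$. Thus $Y_0$ is isomorphic to a complemented subspace of $X_0$, and it has the finite extension property too. If $X$ is a coarse retract of $Y$, we may therefore use Lemma~\ref{blowdown} and Proposition~\ref{linear} once more, with $V=X$, $W=Y$ and $M=Y_0$. This gives $A'$ and $B'$.\qed

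\section{Spaces with unique coarse structure}

\subsection{}\label{space}
Let $G$ and $\{g_k\}$ be as in Fact~\ref{FR}. For a finitely supported sequence $x$ define
\begin{equation}\label{def}
\hat x(k)=\sup_{i\in\N}\,2^{-|i-k|}\,|x(i)|,\qquad
\|x\|=\Bigl\|\sum_{k=1}^\infty\hat x(k)\,g_k\Bigr\|_G .
\end{equation}
The series converges absolutely, since $\sum_k2^{-|i-k|}\le3$ for every $i$. We identify $\hat x$ with its sum. Let $X=X(G)$ be the completion under this norm.

The unit vectors $\{e_i\}$ form a $1$-unconditional basis of $X$ with $1\le\|e_i\|\le3$, and $\|x\|_\infty\le\|x\|$. By continuity, (\ref{def}) holds for all $x\in X$.

Summing geometric series, we get for $m\ge1$ and $d\ge0$
\begin{equation}\label{right}
\|(m+d,\infty)\,\hat x\|\le2^{-d}\|x\|\qquad\mbox{if } x=P_mx ,
\end{equation}
and $\|[1,m]\,\hat x\|\le2^{-d}\|x\|$ if $P_{m+d}x=0$. The map $x\mapsto\hat x$ is subadditive, so the latter estimate gives
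\begin{equation}\label{left}
\|[1,m]\,\hat x\|\le\|P_{m+d}x\|+2^{-d}\|x\|\qquad\mbox{for all } x\in X .
\end{equation}
In particular, if $\{x_n\}$ is bounded and tends to $0$ coordinatewise, then
\begin{equation}\label{null}
\lim_n\|[1,m]\,\hat x_n\|=0\qquad\mbox{for every } m .
\end{equation}

\subsection{}\label{blocks}
Sequences in $X$ can be compared with block sequences in $G$.

\begin{lemma}\label{transfer}
Let $\{x_n\}$ be a seminormalized sequence in $X$, and let $J_1<J_2<\dots$ be finite intervals such that $\sum_n\|\hat x_n-J_n\hat x_n\|<\infty$. Then, after finitely many terms are dropped, $\{x_n\}$ is equivalent to the seminormalized block sequence $\{J_n\hat x_n\}$ of $G$.
\end{lemma}
\proof Let $Z$ be the space of sequences $z=(z(k))_k$ of elements of $c_0$, normed by $\|\sum_k\|z(k)\|_\infty\, g_k\|_G$. The formula
$$
(\Theta x)(k)=\bigl(2^{-|i-k|}x(i)\bigr)_{i\in\N}
$$
defines a linear isometry $\Theta:X\to Z$ with $\|(\Theta x)(k)\|_\infty=\hat x(k)$. Let $z_n$ be the restriction of $\Theta x_n$ to the coordinates $k\in J_n$. Then
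$$
\|\Theta x_n-z_n\|=\|\hat x_n-J_n\hat x_n\|,\qquad
\Bigl\|\sum_na_nz_n\Bigr\|=\Bigl\|\sum_na_nJ_n\hat x_n\Bigr\|
$$
for all finitely non-zero scalars $\{a_n\}$. The principle of small perturbations completes the proof.\qed

By (\ref{null}) and a gliding hump, it follows that {\em every seminormalized coordinatewise null sequence in $X$ has a subsequence equivalent to a block sequence of $\{g_k\}$.}

\subsection{}\label{properties}
We collect the elementary properties of $X$.

\begin{lemma}\label{basic}
The space $X$ is reflexive and strongly asymptotic $c_0$, it contains neither $c_0$ nor any $l_p$, and it is isomorphic to its hyperplanes.
\end{lemma}
\proof A copy of $c_0$ or $l_p$ in $X$ would contain a coordinatewise null sequence equivalent to the unit vector basis of that space; take differences along a coordinatewise convergent subsequence of the basis. By~\ref{blocks} and~\ref{G} this is impossible. Since $X$ has an unconditional basis, it is reflexive by James's theorem.

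Given $n$, let $m$ be such that (\ref{lattice}) holds in $G$ for $n$ vectors supported in $(m,\infty)$. Choose $d$ with $n2^{-d}\le1$. Suppose that $P_{m+d}x_j=0$ for $j\le n$, and let $x=\bigvee_j|x_j|$. Then $\hat x=\bigvee_j\hat x_j$, and (\ref{left}) gives
$$
\|x\|\le\sum_j\|[1,m]\,\hat x_j\|+\Bigl\|\bigvee_j\,(m,\infty)\,\hat x_j\Bigr\|\le(1+C)\max_j\|x_j\| .
$$
So $X$ is strongly asymptotic $c_0$.

Finally, let $Se_i=e_{i+1}$. Replacing $i$ by $i+1$ changes each weight $2^{-|i-k|}$ by a factor of at most $2$. Hence $\frac12\|x\|\le\|Sx\|\le2\|x\|$, and $S$ is an isomorphism of $X$ onto a hyperplane. All hyperplanes of a Banach space are isomorphic.\qed

\subsection{}\label{key}
So one dimension can be moved along the basis of $X$, at the cost of a factor $2$. The next proposition says that infinitely many cannot. We postpone its proof to Section~\ref{semi}.

\begin{prop}\label{fredholm}
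The range of every upper semi-Fredholm operator on $X$ has finite codimension.
\end{prop}

\subsection{}\label{proofmain}
{\bf Proof of Theorem~\ref{main}}\ \
Reflexivity, (a) and (b) follow from Lemma~\ref{basic}.

To prove (c), suppose that each of $X$ and $Y$ is a coarse retract of the other. Take $A$, $B$, $A'$ and $B'$ from Theorem~\ref{retract}. The operator
$$
(B'B)(AA')-I_X=B'(BA-I_Y)A'+(B'A'-I_X)
$$
is compact, so $AA'$ is upper semi-Fredholm on $X$. By Proposition~\ref{fredholm} its range has finite codimension, and hence so does the range of $A$. As $A$ is upper semi-Fredholm, it maps a complement $Y_1$ of its kernel isomorphically onto a finite-codimensional subspace of $X$.

Now $X$ is isomorphic to its hyperplanes, and therefore to all its finite-codimensional subspaces and to all the spaces $X\oplus\R^n$. Thus
$$
Y=Y_1\oplus\ker A\simeq X\oplus\ker A\simeq X .
$$

For the last assertion, take continuum many almost disjoint infinite sets $M_\gamma\subset\N$. Let $G_\gamma$ be the span of $\{g_k\}_{k\in M_\gamma}$ and put $X_\gamma=X(G_\gamma)$. By~\ref{G}, everything above applies to each $X_\gamma$.

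Suppose that an infinite-dimensional space $E$ embeds into both $X_\gamma$ and $X_{\gamma'}$, where $\gamma\ne\gamma'$. Then $E$ is reflexive, so it contains a normalized weakly null sequence. By~\ref{blocks}, some subsequence is equivalent both to a block sequence in $G_\gamma$ and to one in $G_{\gamma'}$. After finitely many terms are dropped, these are disjointly supported in $G$. This contradicts tightness by support.\qed

\section{Semi-Fredholm operators}\label{semi}

We now prove Proposition~\ref{fredholm}. The argument is a variant of Casazza's criterion for a space not to be isomorphic to a proper subspace, which was used in [G.94]. The difference is that we must leave a gap between the support of a vector and that of its image.

\subsection{}\label{sections}
The first step is a uniform lower estimate for rectangular finite sections.

\begin{lemma}\label{gap}
Let $U:X\to X$ be an isomorphic embedding. There are $d\in\N$ and $\delta>0$ such that, for infinitely many $N$,
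\begin{equation}\label{lower}
\|P_{N+2d}\,Ux\|\ge\delta\|x\|\qquad\mbox{for all } x\in P_NX .
\end{equation}
\end{lemma}
\proof Suppose not. Then there are $N_1<N_2<\dots$ and unit vectors $x_n\in P_{N_n}X$ such that $y_n=Ux_n$ satisfies
$$
\|P_{N_n+2n}\,y_n\|<2^{-n} .
$$
The sequence $\{y_n\}$ is seminormalized and coordinatewise null. Since $X$ is reflexive, it is weakly null. As $U$ is an isomorphic embedding, $\{x_n\}$ is weakly null as well.

We cut in the middle of the gap, at $k_n=N_n+n$. By (\ref{right}) and (\ref{left}),
\begin{equation}\label{cut}
\|(k_n,\infty)\,\hat x_n\|\le2^{-n},\qquad
\|[1,k_n]\,\hat y_n\|\le(1+\|U\|)\,2^{-n} .
\end{equation}
Using (\ref{null}), choose by induction $n_1<n_2<\dots$ and integers
$$
0=m_0<k_{n_1}<m_1<k_{n_2}<m_2<\dots
$$
such that
$$
\|[1,m_{j-1}]\,\hat x_{n_j}\|<2^{-j},\qquad
\|(m_j,\infty)\,\hat y_{n_j}\|<2^{-j} .
$$
Put $J_j=(m_{j-1},k_{n_j}]$ and $J_j'=(k_{n_j},m_j]$. These estimates and (\ref{cut}) show that Lemma~\ref{transfer} applies to $\{x_{n_j}\}$ with the intervals $J_j$, and to $\{y_{n_j}\}$ with the intervals $J_j'$.

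The sequences $\{x_{n_j}\}$ and $\{y_{n_j}\}$ are equivalent through $U$. So, after finitely many terms are dropped, the block sequences $\{J_j\hat x_{n_j}\}$ and $\{J_j'\hat y_{n_j}\}$ are equivalent in $G$. They are disjointly supported, which contradicts tightness by support.\qed

\subsection{}\label{prooffredholm}
{\bf Proof of Proposition~\ref{fredholm}}\ \
Suppose that $U$ is upper semi-Fredholm and that its range has infinite codimension. Add to $U$ a finite rank operator which is injective on $\ker U$ and whose range meets $U(X)$ only in $0$. The sum is an isomorphic embedding, and its range still has infinite codimension. So we may assume that $U$ is an isomorphic embedding. Take $d$ and $\delta$ from Lemma~\ref{gap}.

Let $E$ be any subspace of $X$ of dimension $2d+1$, and let $N$ satisfy (\ref{lower}). Then $P_{N+2d}\,U(P_NX)$ has dimension $N$, so it has codimension $2d$ in $P_{N+2d}X$. Hence there are a unit vector $z_N\in E$ and a vector $x_N\in P_NX$ with
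$$
P_{N+2d}\,(z_N-Ux_N)=0 .
$$
By (\ref{lower}), $\|x_N\|\le1/\delta$. Along a subsequence of these $N$, the vectors $z_N$ converge in norm to a unit vector $z\in E$, and the vectors $x_N$ converge weakly to some $x\in X$. Every coordinate of $z-Ux$ vanishes, so $z=Ux$.

Thus $U(X)$ meets every subspace of dimension $2d+1$ non-trivially. Its codimension is therefore at most $2d$, a contradiction.\qed

\section{Strongly asymptotic $c_0$ spaces, further remarks}

We end with what Theorem~\ref{retract} says about Tsirelson's space, and with two comments on its hypotheses.

\subsection{}\label{Tstar}
Recall that $T^*$ is isomorphic to its hyperplanes and to its square [C-S.89].

\begin{cor}
A Banach space is a coarse retract of $T^*$ if and only if it is isomorphic to a complemented subspace of $T^*$.

If $Y$ is coarsely equivalent to $T^*$, then each of $Y$ and $T^*$ is isomorphic to a complemented subspace of the other. If moreover $Y\simeq Y\oplus Y$, then $Y\simeq T^*$.
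\end{cor}
\proof A complemented subspace is clearly a coarse retract. Conversely, let $Y$ be a coarse retract of $T^*$, and take $A$ and $B$ from Theorem~\ref{retract}. By the Riesz theory, $Y=Y_1\oplus Y_2$, where $\dim Y_2<\infty$ and $BA$ restricts to an automorphism of $Y_1$. So $A|_{Y_1}$ has a left inverse. Hence $Y$ is isomorphic to a complemented subspace of $T^*\oplus Y_2\simeq T^*$.

If $Y$ is coarsely equivalent to $T^*$, the same argument applies to $A'$ and $B'$. It shows that a finite-codimensional subspace of $T^*$, which is isomorphic to $T^*$, is isomorphic to a complemented subspace of $Y$. The last assertion follows by Pe\l czy\'nski's decomposition method.\qed

So $T^*$ is determined by its coarse structure provided that every complemented subspace of $T^*$ which contains a complemented copy of $T^*$ is isomorphic to $T^*$. We do not know whether this linear statement is true.

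\subsection{}\label{reflexivity}
Reflexivity cannot be dropped from Theorem~\ref{retract}. The space $c_0$ is strongly asymptotic $c_0$. The space $C[0,1]$ is Lipschitz equivalent to a subset of $c_0$ [A.74] and is an absolute Lipschitz retract [L.64]. It is therefore a coarse retract of $c_0$. Yet no finite-codimensional subspace of $C[0,1]$ embeds linearly into $c_0$.

\subsection{}\label{finitep}
Nor does the theorem hold for strongly asymptotic $l_p$ spaces with $p<\infty$. By~\ref{tsirelson}, $l_p$ is a coarse retract of $T^p$, although it does not embed into $T^p$. The difference can be seen in the last step of Proposition~\ref{linear}. An operator between reflexive spaces which factors through $l_\infty$ must be compact, whereas for $1<p<\infty$ an operator which factors through $L_p$ may be the identity of $l_p$.

\end{document}
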